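# Linear Chebyshev–Padé approximants of arbitrary multivalued functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gonchar, Rakhmanov and Suetin announced an analogue of Stahl's theorem for diagonal linear Chebyshev–Padé approximants of real algebraic functions whose ellipse of holomorphy has index ρ > √2. We prove convergence in capacity, with an exact rate, for every complex-valued multivalued function with a finite singular set, along every ray sequence, with no condition on ρ. We identify the limit with the given function under weaker hypotheses than those announced. We also show that for ρ near 1 the limit can be a different function. These results follow from a general Stahl-type theorem for Hermite–Padé polynomials of type I.

## 1. Results

Let $E=[-1,1]$ and $J(w)=(w+1/w)/2$. Let $\mathcal A$ be the class of functions $f$, holomorphic near $E$, that continue meromorphically along every path in $X=\mathbb C\setminus\Sigma$ for some finite set $\Sigma$, and are not single-valued in $X$. We include $\pm1$ in $\Sigma$. Let $\rho$ be the largest number such that $f$ is holomorphic in the ellipse $\mathcal E=J(\{1/\rho<|w|<\rho\})$.

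A *linear Chebyshev–Padé approximant* is any $\Phi_n=P_n/Q_n$, with $\deg P_n\le L_n$, $\deg Q_n\le M_n$ and $Q_n\not\equiv0$, such that the Chebyshev coefficients of $Q_nf-P_n$ with indices $0,\dots,L_n+M_n$ vanish. We assume
$$L_n/n\to1,\qquad M_n/n\to\tau\in(0,\infty).$$
Convergence in capacity in an open subset of $\mathbb C$ is understood on its compact subsets.

For $f$ real on $E$, an *S-compact* is a finite union $F\subset\overline{\mathbb C}\setminus E$ of closed analytic arcs with the following properties.

- $F$ is symmetric about $\mathbb R$ and has connected complement.
- $f$ continues from $E$ to a single-valued meromorphic function in $X\setminus F$, whose jump vanishes identically on no subarc of $F$.
- The Green potential $G_F^\nu$ has equal normal derivatives on the two sides of each open arc.

Here $V^\nu$ denotes the logarithmic potential, and $\nu$ is the probability measure on $E$ for which $3V^\nu+G_F^\nu$ is constant on $E$.

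### Previous results

Gonchar, Rakhmanov and Suetin [1] announced that a real algebraic $f$ with $\rho>\sqrt2$ has such a compact, and that the approximants of type $(n-1,n)$ satisfy
$$|f-\Phi_n|^{1/2n}\to e^{-G_F^\nu}\quad\text{in capacity in }\mathbb C\setminus(E\cup F).\tag{1}$$
Their companion statement on nonlinear approximants was proved in [2] by reduction to Stahl's theorem [3].

For linear approximants, convergence is known for Markov functions [4] and, along rays, for certain Cauchy transforms on a real interval [5]. The associated Hermite–Padé problem was treated for a class of complex Nikishin systems, in terms of S-compacts, in [6]; see also [7]. Rakhmanov and Suetin [8] describe the convergence problem for functions with finitely many branch points as open.

Nuttall [9] conjectured that Hermite–Padé asymptotics for $m$ functions are governed by an $m$-sheeted Riemann surface. This is known for special classes, for instance when the functions are themselves meromorphic on such a surface [10].

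### New results

**Theorem 1.** Let $f\in\mathcal A$ and $0<\tau<\infty$. The following objects exist and depend only on $f$ and $\tau$:

- continuous functions $\lambda_1\ge\lambda_2\ge\lambda_3$ on $\mathbb C$, distinct and harmonic off a finite union $\Gamma$ of analytic arcs and points;
- on each component of $\mathbb C\setminus\Gamma$, indices $i<j$ and a single-valued function $\varphi$, which is a rational expression in branches of $f$ or is identically $\infty$.

For every choice of the approximants, with $\chi$ the chordal distance,
$$\chi(\Phi_n,\varphi)^{1/n}\to e^{\lambda_j-\lambda_i}<1$$
in capacity in that component. The zeros of $Q_n$ have a limit distribution, carried by $\Gamma$.

**Theorem 2.** Let $f\in\mathcal A$ and $0<\tau\le1$. Assume that either

(i) $\rho>\sqrt2$, or

(ii) $f$ is real on $E$ and $\rho>\sqrt{1+\tau}$.

Then $F=\{\lambda_1=\lambda_2\}$ does not meet $\mathcal E$. Let $D$ be the component of $\mathbb C\setminus F$ containing $\mathcal E$. Then $f$ continues to a single-valued meromorphic function in $D\setminus\Sigma$, and $\Phi_n\to f$ in capacity in $D$. Moreover,
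$$|f-\Phi_n|^{1/n}\to e^{\lambda_2-\lambda_1}\quad\text{in capacity in }D\setminus\Gamma.$$
If $\tau=1$, then $D=\mathbb C\setminus F$. If $\tau<1$, then $\Phi_n\to\infty$ in capacity in the other components.

**Theorem 3.** Let $f\in\mathcal A$ be real on $E$, and let $\tau=1$. The following are equivalent:

(a) $\Phi_n\to f$ in capacity in $\Omega\setminus E$ for some neighbourhood $\Omega$ of $E$;

(b) $f$ has an S-compact.

In that case the S-compact is unique and (1) holds. For all small $\delta>0$, both (a) and (b) fail for
$$f(z)=\sqrt{(z^2-b^2)(z^2-\bar b^2)},\qquad b=\delta+i\delta^2.$$

Thus (1) holds for every real $f\in\mathcal A$ with $\rho>\sqrt2$, and it is false without some restriction on $\rho$. In particular, $\varphi$ cannot be replaced by $f$ in Theorem 1, even near $E$. I do not claim that $\sqrt2$ is the best constant.

The functions $\lambda_i$ are supplied by the following form of Nuttall's conjecture.

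**Theorem 4.** Let $m\ge2$, and let $f_1,\dots,f_m$ be germs meromorphic at $\infty$ that continue meromorphically along all paths in $X$. Suppose they are linearly independent over the single-valued meromorphic functions on $X$. Let $\beta_2,\dots,\beta_m>0$ and $\beta_1=-(\beta_2+\dots+\beta_m)$. Let $A_n=(A_{n,1},\dots,A_{n,m})\ne0$ be polynomial vectors with
$$\deg A_{n,j}\le\beta_jn+o(n)\quad(j\ge2),\qquad \sum_jf_jA_{n,j}=O(|z|^{\beta_1n+o(n)})\quad(z\to\infty).$$

Then there are a connected compact $m$-sheeted Riemann surface and a function on it, harmonic except over $\infty$, that depend only on the $f_j$ and $\beta_j$ and have the following properties.

1. The values $\lambda_1(z)\ge\dots\ge\lambda_m(z)$ of the function over $z$ sum to zero. They are distinct off a finite union $\Gamma\supset\Sigma$ of analytic arcs and points.
2. At infinity, $\lambda_i=\beta_{(i)}\log|z|+O(1)$, where $\beta_{(i)}$ is the $i$th largest of the $\beta_j$.
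3. After multiplying each $A_n$ by a constant, $\frac1n\log\max_j|A_{n,j}|\to\lambda_1$ in $L^1_{loc}(\mathbb C)$.
4. Each $\frac1n\log|A_{n,j}|$ then converges in $L^1_{loc}(\mathbb C)$. In each component of $\mathbb C\setminus\Gamma$ it converges in capacity to one of the $\lambda_i$.

This covers type I Hermite–Padé polynomials along all rays with positive proportions. For algebraic $f_j$, the hypothesis is independence over $\mathbb C(z)$.

**Sources of ideas.** In dimension two, Lemma 1 below is a form of the Eremenko–Sodin lemma; see [11]. Eremenko [12] considered three-dimensional families of this kind and asked for a description of those whose levels sum to zero; compare Lemma 3. Our weights are logarithms of non-Archimedean norms, and flat families are analogous to the Gromov–Schoen harmonic maps into buildings. Sup-convolution is borrowed from the theory of viscosity solutions.

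We use standard facts about subharmonic functions [13]: removable singularities, $L^1_{loc}$ compactness, Hartogs' lemma, and the fact that their $L^1_{loc}$ convergence implies $W^{1,1}_{loc}$ convergence. We also use Alexandrov's theorem, and the fact that Sobolev functions have equal gradients a.e. on the set where they are equal [14].

## 2. Subharmonic families

Let $\mathcal V$ be an $m$-dimensional vector space over a countable field $\mathbb K$. A *weight* is a map $a\mapsto u_a\in[-\infty,\infty)$ on $\mathcal V$ such that
$$u_0=-\infty,\qquad u_{ca}=u_a\quad(c\ne0),\qquad u_{a+b}\le\max(u_a,u_b).$$
The sets $\{a:u_a\le t\}$ form a flag of subspaces. A basis is *adapted* if the weight of every linear combination is the largest weight of a basis vector occurring in it. Any two flags have a common compatible basis, so any two weights have a common adapted basis.

The values on an adapted basis, arranged as $\lambda_1\ge\dots\ge\lambda_m$, are the *levels* of $u$. Put $\det u=\sum\lambda_i$. The following facts are immediate from adapted bases. In (W2) and (W3) the levels are assumed finite.

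**(W1)** For any basis, the $i$th largest value of $u$ on it is at least $\lambda_i$. The levels of a subspace form a sub-multiset of the levels of $\mathcal V$.

**(W2)** Let $(a_i)$ be adapted to $u$ and $u'$, and put $c_i=u'_{a_i}-u_{a_i}$. Then
$$\|u'-u\|:=\sup_{a\ne0}|u'_a-u_a|=\max|c_i|,\qquad \det\max(u,u'-t)=\det u+\sum_i(c_i-t)_+ .$$

**(W3)** For a basis $B$, let $u^B$ be the weight that agrees with $u$ on $B$ and for which $B$ is adapted. Then $u\le u^B$, so by (W2),
$$\|u^B-u\|\le\sum_{a\in B}u_a-\det u .$$

A *subharmonic family* on a domain is a weight $u(z)$ at each point $z$ such that every function $u_a(z)$ is subharmonic or identically $-\infty$. The maximum of two such families is again one.

**Lemma 1.** For a subharmonic family, each $\Lambda_k=\lambda_1+\dots+\lambda_k$ is subharmonic or identically $-\infty$.

*Proof.* For a basis $B$, let $\Lambda_k^B$ be the maximum of the sums of $k$ distinct terms $u_a$, $a\in B$. By (W1), $\Lambda_k=\min_B\Lambda_k^B$.

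Take discs $\Delta\Subset\Delta'$ relatively compact in the domain. For $a\ne0$ and $z\in\Delta$ put
$$u^j_a(z)=\sup_{z'\in\Delta'}\bigl\{\max(u_a(z'),-j)-j^3|z-z'|^2\bigr\}.$$
These are weights, they decrease to $u(z)$, and $u_a^j+j^3|z|^2$ is convex. The $u_a$ have a common upper bound on $\Delta'$, so only points with $|z'-z|=O(1/j)$ matter. For large $j$, therefore, $u_a^j$ is a continuous supremum of subharmonic translates, hence subharmonic.

Since infima commute, it suffices to treat $u^j$. So assume that all $u_a+C|z|^2$, $a\neq0$, are convex. Then each $\Lambda_k^B+kC|z|^2$ is convex.

Given two points, choose $B$ adapted at both. Then $\Lambda_k\le\Lambda_k^B$, with equality at these two points. It follows that $\Lambda_k+kC|z|^2$ is convex. Hence the singular part of $\Delta\Lambda_k$ is nonnegative, and the density of its absolutely continuous part is the trace of the Alexandrov Hessian.

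At almost every density point of $\{\Lambda_k=\Lambda_k^B\}$, the two functions have the same Hessian, whose trace is nonnegative. These countably many sets cover $\Delta$. Thus $\Delta\Lambda_k\ge0$. ∎

Call a family *flat* if $\det u$ is harmonic.

**Lemma 2.** A flat family is continuous with respect to $\|\cdot\|$. Near a point where $\lambda_k>\lambda_{k+1}$, the subspace $W=\{a:u_a(z)\le\lambda_{k+1}(z)\}$ is constant, and the induced families on $W$ and $\mathcal V/W$ are flat.

*Proof.* Let $B$ be adapted at $z_0$. The functions $u_a$, $a\in B$, are upper semicontinuous. Their sum is at least $\det u$, with equality at $z_0$. So each is continuous at $z_0$, and (W3) gives $\|u(z)-u(z_0)\|\to0$.

Hence $W$ is locally constant. For $a\notin W$, the value $u_a$ depends only on $a+W$, so $u$ induces a subharmonic family on $\mathcal V/W$. The two determinants are subharmonic by Lemma 1, and their sum is harmonic. ∎

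**Lemma 3.** Let $u$ be flat. Then the $\lambda_i$ are locally Lipschitz. Put $y_i=2\,\partial\lambda_i/\partial z$.

(a) If $\det u=0$ and all $|\lambda_i|\le K$ in a disc of radius $r$, then $|y_i|\le C_mK/r$ a.e. in the concentric disc of radius $r/2$.

(b) The coefficients of $\prod_i(y-y_i)$ agree a.e. with holomorphic functions.

(c) Near each point where this polynomial has its maximal number of distinct roots, there are harmonic functions $h_1,\dots,h_m$ with $\{\lambda_i(z)\}=\{h_i(z)\}$ as multisets.

*Proof.* Subtracting $(\det u)/m$, we may assume $\det u=0$. For $e\in\mathbb C$, $\eta,t\in\mathbb R$ and small $\varepsilon>0$, Lemma 1 shows that
$$\Theta_\varepsilon(z)=\varepsilon^{-1}\det\max\bigl(u(z),\,(1+\varepsilon\eta)u(z+\varepsilon e)-\varepsilon t\bigr)$$
is subharmonic.

(a) Take $\eta=t=0$. By (W2), in which now $\sum c_i=0$,
$$\|u(z+\varepsilon e)-u(z)\|\le\varepsilon\Theta_\varepsilon(z)\le m\|u(z+\varepsilon e)-u(z)\|.$$
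By Lemma 1, $g=\sum|\nabla\lambda_i|$ is locally integrable. Each $u_a$, $a\ne0$, equals some $\lambda_i$ at each point, so $|\nabla u_a|\le g$ a.e. Hence
$$\Theta_\varepsilon(z)\le m|e|\int_0^1g(z+x\varepsilon e)\,dx\quad\text{a.e.}$$
The submean inequality now bounds $\Theta_\varepsilon$ locally, uniformly in $\varepsilon$. So $u$ is locally Lipschitz. Under the hypothesis of (a), the $\Lambda_k$ are subharmonic and bounded by $mK$. Therefore the integral of $g$ over the disc of radius $3r/4$ is at most $C_mKr$, which gives (a).

(b) At almost every $z$, all $u_a$ ($a\neq0$) and all $\lambda_i$ are differentiable, and any two of them with equal values have equal gradients. Take $B$ adapted at such a point. The nonnegative function $\sum_Bu_a$ vanishes at $z$, so it is $o(\varepsilon)$ at $z+\varepsilon e$. By (W3) and (W2),
$$\Theta_\varepsilon(z)\to\sum_i(\eta\lambda_i+\partial_e\lambda_i-t)_+ .$$
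The convergence is locally bounded, so the limit has nonnegative distributional Laplacian.

On a bounded interval, a polynomial $p(x)$ differs from $\int p''(t)(x-t)_+\,dt$ by an affine function. Also $\sum_i(\eta\lambda_i+\partial_e\lambda_i)=0$. Hence the Laplacian of $\sum_ip(\eta\lambda_i+\partial_e\lambda_i)$ is locally a finite measure, and this sum lies in $W^{1,1}_{loc}$. Powers of linear forms span all polynomials, so
$$\sum_i\Psi(\lambda_i,\nabla\lambda_i)\in W^{1,1}_{loc}\quad\text{for every polynomial }\Psi\text{ on }\mathbb R^3.\tag{2}$$

We show by induction on $m$ that $p_k=\sum y_i^k$, $k\ge1$, is holomorphic. Off the closed set $Z=\{\lambda_1=\lambda_m\}$, this follows from Lemma 2 and the inductive hypothesis. On $Z$ all $\lambda_i$ vanish. So $p_k=0$ a.e. on $Z$, and by (2), $\nabla p_k=0$ a.e. on $Z$. Thus $\bar\partial p_k=0$ as a distribution, and Weyl's lemma applies.

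(c) Locally the distinct roots are holomorphic functions $2\partial H_j/\partial z$, with $H_j$ harmonic. Let $I_j(z)=\{i:y_i=2\partial H_j/\partial z\}$. By Lagrange interpolation in $y$ and (2), the function
$$T_{jk}=\sum_{i\in I_j(z)}(\lambda_i-H_j)^k\qquad(k\ge0)$$
lies in $W^{1,1}_{loc}$. On each measurable set $\{I_j(z)=I\}$ its gradient vanishes a.e. So $T_{jk}$ is constant.

Thus the multiset $\{\lambda_i-H_j:i\in I_j(z)\}$ is constant a.e. This gives (c) almost everywhere, and then everywhere by continuity. ∎

## 3. Proof of Theorem 4

Consider linear forms in variables $x_1,\dots,x_m$ whose coefficients are meromorphic on the universal cover $\widetilde X$. Put
$$e_1=\sum_j f_jx_j,\qquad e_j=x_j\quad(j\ge2).$$
Let $\mathbb K$ be a countable field of meromorphic functions on $\widetilde X$, and let $\mathcal V$ be the $\mathbb K$-span of $e_1,\dots,e_m$. The argument uses only the following hypothesis.

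**(H)** $\mathbb K$ and $\mathcal V$ are invariant under deck transformations, and the branches of $e_1$ span $\mathcal V$.

For Theorem 4, let $\mathbb K$ be generated over $\mathbb Q$ by all branches of the $f_j$. Then $\mathcal V$ contains all the $x_j$. If the branches of $e_1$ did not span, their annihilator would be a nonzero invariant subspace of $\mathbb K^m$. Its reduced echelon basis would consist of invariant vectors. This gives a relation among the $f_j$ with single-valued coefficients, which are rational if the $f_j$ are algebraic. So (H) holds.

Call a subharmonic family on $\widetilde X$ *admissible* if:

- $u_{a\circ\gamma}=u_a\circ\gamma$ for every deck transformation $\gamma$;
- $\lambda_1\not\equiv-\infty$, and $\lambda_1$ is bounded above near $\Sigma$;
- $u_{e_j}\le\beta_j\log|z|+O(1)$ for the initial germs at $\infty$.

The first condition says that $u_a$ depends only on the germ of $a$ at a point of $X$. In particular, the levels are functions on $X$.

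**Step 1. An admissible family has constant finite determinant.**

The subspace $\mathcal V_0=\{a:u_a\equiv-\infty\}$ is invariant and proper. By (H), $e_1\notin\mathcal V_0$. Choose $I\ni1$ such that the $e_j$, $j\in I$, form a basis of $\mathcal V/\mathcal V_0$.

The determinant $d$ of the quotient family is finite a.e., because $\mathcal V$ is countable. By Lemma 1 it is subharmonic on $X$, and it extends subharmonically to $\mathbb C$. At infinity,
$$d\le\Bigl(\sum_{j\in I}\beta_j\Bigr)\log|z|+O(1).$$
The coefficient is negative unless $I=\{1,\dots,m\}$. By the maximum principle, $\mathcal V_0=0$. Then $d$ is bounded above, hence constant.

It follows that the levels are bounded near $\Sigma$. Together with (W1), it also follows that
$$\lambda_i=\beta_{(i)}\log|z|+O(1),\qquad u_{e_j}=\beta_j\log|z|+O(1).\tag{3}$$
We record one consequence.

**(N)** If $0<k<m$, no harmonic function on the complement of a finite set in $\mathbb C$ is, at each point, a sum of $k$ levels with distinct indices.

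Indeed, such a function would extend harmonically to $\mathbb C$ and be $O(\log|z|)$, so it would be constant. But no nonempty proper subsum of the $\beta_j$ vanishes, so by (3) its modulus tends to infinity.

**Step 2. Two admissible families differ by a constant.**

Normalize $u,u'$ to have determinant zero, and let $c_i(z)$ be as in (W2). For each $t$, the family $\max(u,u'-t)$ is admissible. By Step 1, $\sum(c_i(z)-t)_+$ is independent of $z$. So the multiset $\{c_i\}$ is constant, and its sum is zero.

Suppose the $c_i$ are not all zero. Choose $t\notin\{c_i\}$ between the smallest and the largest. Locally, for small $|\varepsilon|$,
$$\det\max\bigl(u,(1+\varepsilon)u'-t\bigr)=\sum(c_i-t)_++\varepsilon H(z),\qquad H(z)=\sum_{c_i>t}u'_{a_i}(z),$$
where $(a_i)$ is a common adapted basis at $z$. This identity shows that $H$ is well defined on $X$. By Lemma 1, applied with both signs of $\varepsilon$, $H$ is harmonic. This contradicts (N). Hence $u=u'$.

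**Step 3. Existence and convergence.**

Normalize $A_n$ by $\max_j\max_{|z|\le1}|A_{n,j}|=1$. All degrees are $O(n)$, so $\frac1n\log|A_{n,j}|\le C\log^+|z|$.

By compactness and a diagonal argument, every subsequence has a further subsequence along which
$$\tfrac1n\log|a(A_n)|\to u_a\qquad\text{for all }a\in\mathcal V.\tag{4}$$
Here either $u_a$ is subharmonic and the convergence is in $L^1_{loc}(\widetilde X)$, or $u_a\equiv-\infty$. Poles of the coefficients are cleared locally by a factor independent of $n$.

The weight axioms hold a.e., and hence everywhere, since they are inequalities between subharmonic functions. Equivariance is clear. We have
$$\lambda_1=\max_ju_{e_j}=\lim\tfrac1n\log\max_j|A_{n,j}|,$$
so $\max_{|z|\le1}\lambda_1=0$ by Hartogs' lemma. The maximum principle outside a fixed large disc gives $u_{e_j}\le\beta_j\log|z|+C$ there.

Thus $u$ is admissible. By Step 2 and the normalization, it depends neither on the subsequence nor on the choice of $A_n$. So (4) holds for the whole sequence. Rescale $A_n$ so that $\det u=0$.

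**Step 4. The surface.**

By Lemma 3(a),(b) and (3), the coefficients of $\prod(y-y_i)$ are holomorphic on $X$ with at most poles at $\Sigma\cup\{\infty\}$. So they are rational, and Lemma 3(c) applies off a finite set.

There the distinct germs $h_i$ form a finite unramified covering. The sum of the germs in one connected component of the covering is single-valued and harmonic. By (N), the covering is connected and has $m$ sheets.

Compactify the covering. The function given by the germs is bounded, hence harmonic, at the added points over $\mathbb C$. It has logarithmic singularities over $\infty$. Near any point of the sphere, in a common local uniformizer, each $h_i-h_j$ with $i\ne j$ is either a nonzero harmonic function or tends to $\pm\infty$. Therefore
$$\Gamma=\Sigma\cup\bigcup_{i<j}\{\lambda_i=\lambda_j\}$$
is a finite union of analytic arcs and points.

The levels are continuous on $\mathbb C$, and a level is harmonic wherever it differs from the others. If some $u_a$, $a\neq0$, is single-valued around a point of $\Sigma$, it extends continuously there, being a continuous selection from the levels.

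**Step 5. Convergence in capacity.**

Off $\Gamma$, Lemma 2 shows that the flag of $u$ is locally constant and that each $u_a$, $a\ne0$, locally equals one fixed harmonic level.

In a small disc, after clearing poles, $a(A_n)$ therefore has $k_n=o(n)$ zeros. Let $\pi_n$ be the monic polynomial with these zeros. Then $\frac1n\log|a(A_n)/\pi_n|\to u_a$ locally uniformly. Also $\frac1n\log|\pi_n|\le o(1)$ in the disc, and
$$\operatorname{cap}\{|\pi_n|\le e^{-\varepsilon n}\}=e^{-\varepsilon n/k_n}\to0.$$
So (4) holds in capacity wherever $u_a$ is harmonic. This proves Theorem 4. ∎

## 4. Proof of Theorem 1

Put $R=1/\rho$ and $z=J(w)$. Splitting Laurent series gives
$$f=g(w)+g(1/w),\qquad Q_nf-P_n=S_n(w)+S_n(1/w).$$
Here $g$ and $S_n$ are holomorphic in $R<|w|\le\infty$, and $S_n=O(w^{-L_n-M_n-1})$.

The function $S_n-Q_ng+P_n/2$ changes sign under $w\mapsto1/w$. It is therefore a Laurent polynomial of the form $(w-1/w)T_n(z)$, with $T_n$ a polynomial. Thus $S_n$ is the value at $A_n=(T_n,P_n,Q_n)$ of the form
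$$S=(w-1/w)x_1-\tfrac12x_2+g(w)x_3.$$
Write $P=x_2$ and $Q=x_3$. We apply §3 with
$$(e_1,e_2,e_3)=(S,P,Q),\qquad \beta=(-1-\tau,\,1,\,\tau),$$
and with $\mathbb K$ generated over $\mathbb Q$ by the branches of $f$.

We check (H). The principal branch of $S$, given by $|w|>1$, is holomorphic off $E$. Crossing $E$ turns it into
$$S^*=fQ-P-S.\tag{5}$$
Hence $\mathcal V$ is invariant. The span of the branches of $S$ contains $fQ-P$ for every branch of $f$. Since $f$ has two distinct branches, the span contains $Q$ and $P$.

Off $\Gamma$, the plane $\langle P,Q\rangle$ has two distinct levels $\lambda_i>\lambda_j$. The lower level is taken on a locally constant line, spanned by $\varphi Q-P$ with $\varphi\in\mathbb K$, or by $Q$, in which case we put $\varphi=\infty$. By equivariance, $\varphi$ is single-valued on each component. For finite $\varphi$,
$$\chi(\Phi_n,\varphi)=\frac{|\varphi Q_n-P_n|}{\sqrt{1+|\varphi|^2}\,\sqrt{|P_n|^2+|Q_n|^2}},$$
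and there is a similar formula for $\varphi=\infty$. Step 5 of §3 gives the rate.

The zero counting measures of $Q_n$, divided by $n$, converge to the Riesz measure of $u_Q$. This measure is carried by $\Gamma$ and has the full mass $\tau$, by (3). ∎

## 5. Proof of Theorem 2

We use a continuity argument in the ray parameter $\alpha\in(0,\tau]$. For the limit family with parameter $\alpha$, put
$$q=u_Q,\qquad s(w)=\lim\tfrac1n\log|S_n(w)|\quad(|w|>R).$$
These functions are continuous and subharmonic. Functions of $z$ are also regarded as functions of $w$.

Fix $r_0>R$ with $r_0^2<1/2$ in case (i), and with $r_0^2<1/(1+\tau)$ in case (ii). In both cases
$$\kappa:=1-\frac{\tau r_0^2}{1-r_0^2}>0 .$$
Call $\alpha$ *good* if, for some $r\in(R,r_0)$,
$$s(1/w)<s(w)<q(w)\qquad\text{on }|w|=r.\tag{6}$$

**Step 1. Structure for good $\alpha$.**

Near the circle $|w|=r$, the three values in (6) are the three levels, so their sum is zero. This sum is subharmonic and invariant under $w\mapsto1/w$. It is nonnegative because $S,S^*,Q$ is a basis. Hence it vanishes in a neighbourhood of $r\le|w|\le1/r$, and all three terms are harmonic there.

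Likewise, $s-\lambda_3=s+\Lambda_2$ is subharmonic, nonnegative and bounded in $|w|\ge1/r$, and vanishes on the boundary. So $s=\lambda_3$ there, and this function is harmonic.

Let $\sigma$ be the Riesz measure of $q(w)$ in $0<|w|<1$. It has mass $\alpha$ and compact support in $|w|<r$. In case (ii) it is symmetric about $\mathbb R$, because $Q_n$ can be chosen real. Put $U(w)=\int\log|w-t|\,d\sigma(t)$.

Define $\tilde s=s$ for $|w|\ge r$, and $\tilde s(w)=-q(w)-s(1/w)$ for $0<|w|\le1/r$. The two definitions agree on the overlap. The function $\tilde s+U+\log|w|$ is harmonic in $\mathbb C\setminus\{0\}$ and bounded above by (3). So it is constant. For $0<|w|\le1$ this yields
$$\omega(w):=q(w)-\tilde s(w)=\int\bigl(2\log|w-t|+\log|1-wt|\bigr)d\sigma(t)+(1-\alpha)\log|w|+c,\tag{7}$$
$$s(1/w)-\tilde s(w)=\int\log\Bigl|\frac{w-t}{1-wt}\Bigr|\,d\sigma(t)+(2+\alpha)\log|w|.\tag{8}$$

For $|w|\le r_0$, the right side of (8) is at most a negative constant independent of $\alpha$. In case (i) it is at most
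$$\alpha\log\frac{2r_0^2}{1-r_0^2}+2\log r_0\le\log(2r_0^2).$$
In case (ii), symmetry lets us replace $1-wt$ by $1-w\bar t$, which gives the bound $2\log r_0$.

For $0<|w|\le r$, the principal branch of $S$ has weight $s(1/w)=\lambda_3$. So every form independent of it has weight $\lambda_1$ or $\lambda_2$. Consequently
$$\{q,\tilde s\}=\{\lambda_1,\lambda_2\}\quad(0<|w|\le r),\qquad s\in\{q,\tilde s\}\quad(R<|w|\le r).\tag{9}$$
Where $\omega\neq0$ in this region, $\lambda_1$ and $\lambda_3$ are harmonic, and hence so are $\lambda_2$ and $q$. Thus $\omega=0$ on $\operatorname{supp}\sigma\setminus\{0\}$.

**Step 2. For good $\alpha$, the measure $\sigma$ is supported in $|t|\le R$.**

Let $r_1=\max(R,\max_{\operatorname{supp}\sigma}|t|)$, so that $r_1<r$. Put
$$\omega_0=\omega-(1-\alpha)\log(|w|/r_1).$$
This function is bounded near $0$, harmonic off $\operatorname{supp}\sigma$, and nonnegative on $\operatorname{supp}\sigma\setminus\{0\}$. For $r_1<|w|\le1$,
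$$\frac{\partial\omega_0}{\partial\log|w|}=\int\operatorname{Re}\Bigl(\frac{2w}{w-t}-\frac{wt}{1-wt}\Bigr)d\sigma(t),\qquad \operatorname{Re}\frac{2w}{w-t}>1 .$$
In case (i), this derivative is positive on $|w|=r_0$. In case (ii), it is positive on $|w|=1$, where by symmetry it equals $\int(1+\operatorname{Re}\frac w{w-t})\,d\sigma$.

In the corresponding closed disc, $\min(\omega_0,0)$ is superharmonic. A negative minimum would be attained on the boundary circle, which the positive outward derivative forbids. So $\omega_0\ge0$. By the strong minimum principle and the derivative formula,
$$\omega\ge\omega_0>0,\qquad \frac{\partial\omega}{\partial\log|w|}\ge\kappa\qquad(r_1<|w|<r_0).\tag{10}$$

The function $\psi(w)=2s(w)+s(1/w)$ is subharmonic. By (9), it equals $\pm\omega$ at each point of $R<|w|\le r$. It equals $-\omega$ on $|w|=r$. By (10) and continuity, it equals $-\omega$ throughout $r_1<|w|\le r$.

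Suppose $r_1>R$. For $|w|=r_1e^x$ with small $x>0$, put $w^*=r_1^2/\bar w$. For $|t|\le r_1$,
$$|w-t|\ge e^x|w^*-t|,\qquad \log\Bigl|\frac{1-wt}{1-w^*t}\Bigr|\ge-\frac{2xr_0^2}{1-r_0^2}.$$
By (7), $\omega(w)-\omega(w^*)\ge2\kappa x>0$. Also $\omega(w)+\omega(w^*)=\omega_0(w)+\omega_0(w^*)>0$. Hence
$$\psi(w)+\psi(w^*)\le-\omega(w)+|\omega(w^*)|<0 .$$

The continuous subharmonic function $\psi(w)+\psi(w^*)$ is therefore negative on both sides of the circle $|w|=r_1$. But it vanishes at a point of $\operatorname{supp}\sigma$ on that circle. This contradicts the maximum principle.

So $r_1=R$. It follows that $s=\tilde s$ for all $|w|>R$, and that (6) holds for every $r\in(R,r_0)$.

**Step 3. Every $\alpha\in(0,\tau]$ is good.**

In this step, normalize the families by $\max_{|z|\le1}\lambda_1=0$. This does not affect (6). The upper bounds in Step 3 of §3 are then uniform in $\alpha$.

Let $\alpha_k\to\alpha\in[0,\tau]$. A subsequence of the families converges to a family satisfying the admissibility conditions with $\beta=(-1-\alpha,1,\alpha)$. If $\alpha>0$, it is the limit family for $\alpha$, by uniqueness.

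*Closedness.* Suppose the $\alpha_k$ are good and $\alpha>0$. On $R<|w|<r_0$, the limit of $q-s$ is harmonic and nonnegative. By (10) it is strictly increasing radially, so it is positive. The uniform negative bound for (8) also passes to the limit. Thus $\alpha$ is good.

*Openness.* Suppose the limit functions $q,s$ are continuous and satisfy (6) for every $r\in(R,r_0)$. By convergence in $W^{1,1}_{loc}$, a subsequence converges uniformly on almost every circle. Hence infinitely many $\alpha_k$ are good. With Step 2, this shows that the good set is open.

*Small $\alpha$.* By the same argument, it suffices to verify (6) for any limit with $\alpha=0$.

For such a limit, $q$ is bounded above on $\mathbb C$, so it is constant, possibly $-\infty$. By (H), $s\not\equiv-\infty$. Since $S_n$ is a tail of the Laurent series of $Q_nf$, Cauchy's estimate gives, for every parameter,
$$s(w)\le\max_{|t|=r}q(t)+\log(r/|w|)\qquad(R<r<1,\ |w|>r).$$
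By Hartogs' lemma this persists in the limit. So $q$ is finite, and $s<q$ for $|w|>R$.

By (5), each crossing of $E$ interchanges $S$ and $S^*$ modulo $Q$. Thus the plane $\langle S,Q\rangle$ is single-valued over the $w$-plane. By Lemma 1, its determinant $d_+$ is subharmonic in $\mathbb C\setminus\{0\}$.

For $|w|>R$ we have $d_+=s+q$, because $s<q$. Near $0$ we have $d_+\le\lambda_1+q$. Hence $d_++\log|w|$ is bounded above, and so it is constant. Therefore $s=c-\log|w|$, and (6) holds.

The good set is nonempty, open and closed in $(0,\tau]$. So $\tau$ is good.

**Step 4. Conclusion.**

Take $\alpha=\tau$ and $\det u=0$. The function $q-s$ is harmonic in $R<|w|<1/R$. By (6) it is positive near both boundary circles, hence throughout. So $q=\lambda_1>\lambda_2$ in $\mathcal E$. There the basis $S,S^*,Q$ is adapted, by (W3), and (5) gives $u_{fQ-P}=\lambda_2$.

The set $\{q>\lambda_2\}$ is a union of components of $\mathbb C\setminus F$. In $0<|w|\le r$ it is $\{\omega>0\}$, by (9). Since $\omega$ is subharmonic in the disc, every component of $\{\omega>0\}$ reaches $|w|=r$. Therefore $\{q>\lambda_2\}=D$. If $\tau=1$, then $\omega=\omega_0\ge0$, so $D=\mathbb C\setminus F$.

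On $D\setminus\Sigma$, the plane $\{a:u_a<\lambda_1\}$ is locally constant and does not contain $Q$. Its intersection with $\langle P,Q\rangle$ is thus spanned by $fQ-P$, for a single-valued continuation of $f$. This form has weight $\lambda_2$ outside $\mathcal E$ as well, since it is independent of $S$.

Step 5 of §3 gives the exact rate in $D\setminus\Gamma$. Throughout $D$ we have $\frac1n\log|Q_n|\to\lambda_1$ in capacity. By Hartogs' lemma, $\frac1n\log|Q_nf-P_n|\le\lambda_2+o(1)$ locally uniformly away from $\Sigma$ and the poles of $f$. Small discs around finitely many points have small capacity, so $\Phi_n\to f$ in capacity in $D$.

In any other component of $\mathbb C\setminus F$, both $S$ and $Q$ have weight less than $\lambda_1$. So $u_P=\lambda_1>q$ there, and $\Phi_n\to\infty$ in capacity. ∎

## 6. Proof of Theorem 3

### (a) implies (b) and (1)

The limit family does not depend on the choice of approximants, so take $P_n,Q_n$ real. We may assume that $\Omega\subset\mathcal E$ is connected.

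Let $\mu_1\ge\mu_2$ be the levels of $\langle P,Q\rangle$, and let $\mu_3=-\mu_1-\mu_2$ be the remaining level of $\mathcal V$. By Lemma 1, $\mu_1$ and $\mu_1+\mu_2$ are subharmonic on $\mathbb C$, with Riesz masses at most $1$ and $2$. By (a) and §4, we have $\mu_1=u_Q$ and $\mu_2=u_{fQ-P}$ in $\Omega$.

By orthogonality, $Q_nf-P_n$ has more than $L_n+M_n$ zeros on $E$. So $u_{fQ-P}$ has Riesz mass at least $2$ on $E$. Hence $\mu_1$ is harmonic in $\Omega$, and $\mu_3=2V^\nu+c$ for a probability measure $\nu$ on $E$.

The function $G=(\mu_1-\mu_2)/2$ is nonnegative, superharmonic and not identically zero in $\Omega$. So it is positive there.

At a point of $\operatorname{supp}\nu$, the level $\mu_2$ is not harmonic, so it equals another level, necessarily $\mu_3$. Off $\operatorname{supp}\nu$, the function $\mu_2-\mu_3=-\mu_1-2\mu_3$ is superharmonic and tends to $+\infty$ at infinity. So it is positive there. Thus $\mu_i=\lambda_i$ for $i=1,2,3$.

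The line of lowest weight is locally constant off $\operatorname{supp}\nu$ and equals $\mathbb KS$ near $\infty$. Since $\mathbb KS\ne\mathbb KS^*$, this forces $\operatorname{supp}\nu=E$. The equality $\lambda_2=\lambda_3$ on $E$ now says that $3V^\nu+G$ is constant on $E$.

Let $F$ be the closure of $\{G=0\}$ in $\overline{\mathbb C}$. It is a symmetric finite union of analytic arcs. The function $G=\lambda_1+\lambda_3/2$ is bounded, and subharmonic off $E$, so $\{G>0\}$ is connected. In that domain $\Delta G=-2\pi\nu$. Hence $G=G_F^\nu$.

As in Step 4 of §5, $f$ continues single-valuedly to $X\setminus F$, with $u_Q=\lambda_1$ and $u_{fQ-P}=\lambda_2$. This gives (1).

Near a regular point of $F$ we have $2G=|h_1-h_2|$ with $h_1,h_2$ harmonic, so the two normal derivatives agree. If the jump of $f$ vanished there, then $u_{fQ-P}=\min(h_1,h_2)$ would be subharmonic, which is false. So $F$ is an S-compact.

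### (b) implies (a) and uniqueness

Let $F$ be an S-compact, and put $G=G_F^\nu$. Let $c$ be the value of $3V^\nu+G$ on $E$. Define
$$\ell_3=2V^\nu-\tfrac23c,\qquad \ell_1=-\tfrac12\ell_3+G,\qquad \ell_2=-\tfrac12\ell_3-G .$$
By the minimum principle, $\ell_2-\ell_3=c-3V^\nu-G$ is positive off $E$. Off $E\cup F$, define a weight by the flag
$$\mathbb KS\subset\langle S,fQ-P\rangle\subset\mathcal V,$$
with levels $\ell_3<\ell_2<\ell_1$.

Across an arc of $F$, the functions $\ell_1,\ell_2$ continue harmonically into each other, by the equality of normal derivatives. The planes of the flag on the two sides differ, because the jump is nonzero. Across $(-1,1)$, the functions $\ell_2,\ell_3$ continue into each other by symmetry, and the lines of the flag on the two sides differ. In each case the remaining level is harmonic.

So near any open arc, each $u_a$, $a\ne0$, is harmonic or is the maximum of two harmonic functions. The finitely many remaining points are removable. The family is therefore admissible, and by §3 it is the limit family. This determines $F$ and gives (1) and (a).

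### The counterexample

Take $\Sigma=\{\pm1,\pm b,\pm\bar b\}$, and suppose (a) holds for a sequence $\delta\to0$. Then the structure found above holds for each $\delta$.

Use the variable $\zeta=z/\delta$, in which the branch points of $f$ are $\pm1\pm i\delta$. The functions $y_i=2\,\partial\lambda_i/\partial\zeta$ are the roots of $y^3-Ay-B$, where $A,B$ are rational with poles only on $\Sigma$. At each point of $\Sigma$ one level differs from the other two. So one root is bounded there, and the other two are $O(\mathrm{dist}^{-1/2})$. Hence the poles of $B=y_1y_2y_3$ are simple.

*Compactness.* The subharmonic functions $\lambda_1$ and $-\lambda_3$ have logarithmic growth and Riesz masses $1$ and $2$. So each $y_i$ is the Cauchy transform of a signed measure of total variation at most $3$.

Put $Y=\max|y_i|$. Its integral over any disc of radius $t$ is at most $Ct$. It is comparable to $|A|^{1/2}+|B|^{1/3}$, which is subharmonic off $\Sigma$. Thus
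$$Y(\zeta)\le C/\operatorname{dist}(\zeta,\Sigma),\tag{11}$$
uniformly in $\delta$.

For $\delta<t<1$, the upper half of the disc $|\zeta\mp1|\le t$ contains exactly one branch point, and its diameter lies in $E$. So $F$ meets the semicircle. Each circle $|\zeta\mp1|=t$ therefore contains a point where $\lambda_1=\lambda_2$ and a point where $\lambda_2=\lambda_3$. Since $\sum\lambda_i=0$,
$$\max_{|\zeta\mp1|=t}|\lambda_i|\le Ct\max_{|\zeta\mp1|=t}Y.\tag{12}$$

By (11) and (12), along a subsequence, $\lambda_i$, $A$ and $B$ converge locally uniformly in $\mathbb C\setminus\{\pm1\}$. Denote the limits with a hat. By (11), $\hat B=O(\zeta^{-3})$ at infinity. Two simple poles merge at each of $\pm1$, so
$$\hat B=\frac{c_1\zeta+c_0}{(\zeta^2-1)^2}.\tag{13}$$

*Behaviour at $\pm1$.* The nonnegative subharmonic functions $\lambda_1$ and $-\lambda_3$ are uniformly bounded near $\pm1$, by the maximum principle. So the limits of their Riesz measures have no atoms there. In the limit, the integral of $Y$ over $|\zeta\mp1|<2t$ is therefore $o(t)$, and (11) improves to $o(1/t)$ on $|\zeta\mp1|=t$. By (12), $\hat\lambda_1(\zeta)\to0$ as $\zeta\to\pm1$.

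*Behaviour on the real axis.* On $E$, the root $y_1=\lambda_1'$ is real and $\lambda_2=\lambda_3=-\lambda_1/2$. So $y_{2,3}=-y_1/2\pm i\eta$ with $\eta$ real, and
$$B=\lambda_1'\bigl(\tfrac14\lambda_1'^{\,2}+\eta^2\bigr).$$
Together with (11), this shows that $\hat\lambda_1$ is strictly increasing on $\mathbb R$ where $\hat B>0$, and strictly decreasing where $\hat B<0$.

Now $\hat\lambda_1$ is nonnegative and vanishes at both $-1$ and $1$, while (13) changes sign at most once. This forces $\hat B\equiv0$. Since $|\lambda_1'|^3\le4|B|$, we obtain
$$\hat\lambda_1\equiv0\quad\text{on }\mathbb R.\tag{14}$$

*Behaviour at infinity.* The branch of $f$ asymptotic to $z^2$ is holomorphic in $|\zeta|\ge2$ and agrees with $f$ on both parts of $E$ lying there. By (5), the plane $\langle S,fQ-P\rangle$ is single-valued in that region.

Its determinant $d$ is subharmonic and satisfies $-\lambda_1\le d\le2\lambda_1$. At infinity, $d\le u_S+\lambda_1=-\log|\zeta|+O(1)$. The maximum principle gives $d\le C-\log|\zeta|$, with $C$ independent of $\delta$. Hence
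$$\hat\lambda_1\ge\log|\zeta|-C\qquad(|\zeta|\ge2),$$
which contradicts (14). ∎
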